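\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Sp}{\mathbb S}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Static spaces and Einstein metrics on spheres]
{Vacuum static spaces and Einstein metrics on all spheres of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{vacuum static space, Einstein metric, Fischer--Marsden conjecture, cosmic no-hair conjecture, Hopf fibration}
\subjclass[2020]{Primary 53C25; Secondary 53C21, 83C20}

\begin{abstract}
We construct non-round vacuum static metrics and non-round Einstein metrics on the standard sphere of every sufficiently large dimension, even or odd. Their number tends to infinity with the dimension. Consequently, in all large dimensions, the Fischer--Marsden conjecture fails on the sphere itself and the cosmic no-hair conjecture fails on the ball.
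\end{abstract}

\maketitle

\section{Introduction}

A {\it vacuum static space} is a Riemannian manifold $(M^n,g)$ together with a smooth function $f\not\equiv0$ which solves
\begin{equation}\label{static}
\mathrm{Hess}\,f=f\Big(Rc-\frac{R}{n-1}\,g\Big).
\end{equation}
Where $f\neq0$, this says that the space-time $g-f^2d\theta^2$ solves the vacuum Einstein equation with a cosmological constant, or equivalently that $g+f^2d\theta^2$ is an Einstein metric. The solutions of \eqref{static} also form the cokernel of the linearized scalar curvature operator. Bourguignon \cite{Bo} and Fischer--Marsden \cite{FM} studied them for this reason, and the latter work led to the following conjecture.

\medskip
\noindent\textbf{Fischer--Marsden Conjecture.}
\emph{A closed vacuum static space with positive scalar curvature is Einstein, and hence a round sphere.}

\medskip
Kobayashi \cite{Ko} and Lafontaine \cite{La} found counterexamples on $\Sp^1\times\Sp^{n-1}$ and classified the locally conformally flat spaces. Qing--Yuan \cite{QY} treated the Bach-flat case. The case of harmonic curvature was treated by Kim--Shin \cite{KS} in dimension four, and by Li \cite{Li} and Kim \cite{Kim} in higher dimensions. Apart from the round sphere, every compact space in these classifications has infinite fundamental group or is covered by a product. Thus they leave the conjecture open when $M$ is diffeomorphic to a sphere. See Yun--Hwang \cite{YH} for a recent rigidity theorem under curvature assumptions.

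A closely related problem is the cosmic no-hair conjecture of Boucher--Gibbons--Horowitz \cite{BGH}, originally posed for $n=3$. It asks whether a compact vacuum static space with $R>0$, whose potential vanishes exactly on its connected boundary, must be a round hemisphere. Gibbons--Hartnoll--Pope \cite{GHP} observed that the Einstein metrics of B\"ohm \cite{B1} give counterexamples on balls for $4\le n\le8$. Their doubles are non-round vacuum static spheres. Non-standard static metrics on balls are now known for $4\le n\le12$; see Medvedev \cite{Me}.

The difficulty in going further is that a counterexample on the $n$-ball produces a non-round Einstein metric on $\Sp^{n+1}$. On odd-dimensional spheres such metrics were found by Jensen \cite{Je}, Bourguignon--Karcher \cite{BK} and Boyer--Galicki--Koll\'ar \cite{BGK}. To our knowledge, the only even-dimensional spheres known to carry them are $\Sp^6$ and $\Sp^8$ (B\"ohm \cite{B1}; see also Chi \cite{Chi}), $\Sp^{10}$ (Nienhaus--Wink \cite{NW}) and $\Sp^{12}$ (Buttsworth--Hodgkinson \cite{BH}).

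In this paper we settle these existence problems in all but finitely many dimensions.

\begin{theorem}\label{thmstatic}
For every $k\ge1$ there is $n_k$ such that, for every $n\ge n_k$, the standard sphere $\Sp^n$ carries $k$ pairwise non-isometric vacuum static structures $(g,f)$ with $R=n-1$ and the following properties.

\smallskip
{\rm (i)} The metric $g$ is neither Einstein nor homogeneous.

\smallskip
{\rm (ii)} The set $\{f\ge0\}$ is diffeomorphic to the closed $n$-ball, and $\{f=0\}$ is its boundary.
\end{theorem}

These spaces are totally geodesic equators of the following Einstein manifolds.

\begin{theorem}\label{thmeinstein}
For every $k\ge1$ and every $n\ge n_k$, the standard sphere $\Sp^{n+1}$ carries $k$ pairwise non-isometric inhomogeneous Einstein metrics with Einstein constant $1$. If we write
\[
n+1=4m+4+p,\qquad p\in\{2,3,4,5\},
\]
they are invariant under the linear action of $O(p+1)\times Sp(m+1)Sp(1)$. In particular, every sphere of sufficiently large dimension admits a non-round Einstein metric.
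\end{theorem}

\begin{remark}
The Einstein metrics are invariant under the antipodal map, so they descend to $\mathbb{RP}^{n+1}$. The number $n_k$ comes from a compactness argument, and we do not estimate it. Thus finitely many dimensions are not decided here, among them the original case $n=3$ of \cite{BGH}.
\end{remark}

Let us describe the construction. We regard $\Sp^{n+1}$ as the join of $\Sp^p$ and $\Sp^{4m+3}$, and shrink the fibers of the Hopf fibration $\Sp^3\to\Sp^{4m+3}\to\mathbb{HP}^m$. Transversally to $\mathbb{HP}^m$, a neighborhood of $\Sp^{4m+3}$ then looks like $\R^{p+1}\times\Sp^3$, whose dimension does not depend on $m$. As $m\to\infty$, the Einstein equation becomes the equation of a shrinking Ricci soliton on this space. For $2\le p\le5$ its solutions oscillate about the Ricci-flat cone over $\Sp^p\times\Sp^3$, and these four values of $p$ cover all residues modulo $4$.

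The oscillation and its use in counting solutions are due to B\"ohm \cite{B1,B2}. Shrinking solitons near these cones were constructed by Angenent--Knopf \cite{AK}, and Section~\ref{inner} proves what we need of this picture. The relation between Einstein metrics of very large dimension and the Ricci flow is also a known idea; compare Perelman \cite[\S6]{Pe}. The new step is to use the Hopf fibration to close up the conical end of such a soliton to a sphere, with estimates uniform in $m$.

Section~\ref{prelim} contains the equations and their solutions near the first singular orbit. Section~\ref{outer} gives a condition under which a solution closes up at the second singular orbit. The limit $m=\infty$ is studied in Section~\ref{inner}, and the theorems are proved in Section~\ref{proofs}.

\section{Preliminaries}\label{prelim}

Throughout the paper $p\in\{2,3,4,5\}$ is fixed, and
\[
\ell=p+3,\qquad \alpha=\sqrt{\frac{p-1}{\ell-1}},\qquad \beta=\sqrt{\frac{2}{\ell-1}},\qquad N=4m .
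\]

\subsection{The Einstein equations}
Split the unit round metric of $\Sp^{4m+3}$ into its vertical and horizontal parts $g_{\mathcal V}+g_{\mathcal H}$ for the Hopf fibration. We consider metrics
\begin{equation}\label{ansatz}
\hat g=dt^2+a(t)^2g_{\Sp^p}+b(t)^2g_{\mathcal V}+c(t)^2g_{\mathcal H}.
\end{equation}
By the formulas for the canonical variation \cite[Chapter 9]{Be}, a level set of $t$ has Ricci eigenvalues
\begin{equation}\label{ricci}
r_a=\frac{p-1}{a^2},\qquad r_b=\frac{2}{b^2}+\frac{Nb^2}{c^4},\qquad r_c=\frac{N+8}{c^2}-\frac{6b^2}{c^4},
\end{equation}
of multiplicities $p$, $3$ and $N$. Put $H=p\dot a/a+3\dot b/b+N\dot c/c$ and $\Delta=\partial_t^2+H\partial_t$. The Ricci tensor of $\hat g$ is diagonal by symmetry. The tangential part of $Rc(\hat g)=\hat g$ is
\[
\Delta\log a=r_a-1,\qquad \Delta\log b=r_b-1,\qquad \Delta\log c=r_c-1 .
\]

We introduce
\[
\eps=\frac1{N+8},\qquad z=\frac1\eps-c^2,\qquad s=1-\eps z=\eps c^2,\qquad q=\frac{\eps b^2}{s}=\frac{b^2}{c^2}.
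\]
Then the tangential equations become
\begin{equation}\label{system}
\begin{gathered}
\Delta\log a=\frac{p-1}{a^2}-1,\qquad
\Delta\log b=\frac2{b^2}-1+(1-8\eps)\frac qs,\\
\Delta z=-2z+12q-\frac{\eps\dot z^2}{s},\qquad
H=p\frac{\dot a}a+3\frac{\dot b}b-(1-8\eps)\frac{\dot z}{2s}.
\end{gathered}
\end{equation}
If $Rc(\hat g)=\hat g$, the Gauss equation gives in addition the constraint
\begin{equation}\label{constraint}
\begin{aligned}
H^2-p\frac{\dot a^2}{a^2}-3\frac{\dot b^2}{b^2}&-\eps(1-8\eps)\frac{\dot z^2}{4s^2}\\
&=\frac{p(p-1)}{a^2}+\frac6{b^2}+(1-8\eps)\frac{z-3q}{s}-(p+2).
\end{aligned}
\end{equation}
With $s=1-\eps z$ and $q=\eps b^2/s$, these equations for $(a,b,z)$ make sense for real $\eps$, including $\eps=0$. In that case they describe a gradient shrinking Ricci soliton $dt^2+a^2g_{\Sp^p}+b^2g_{\Sp^3}$ with potential $z/2$.

\subsection{Solutions near the first singular orbit}
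We recall the classical theorem of Briot and Bouquet, with parameters.

\begin{lemma}\label{BB}
Let $\mathcal F(t,X,\nu)$ and $X_0(\nu)$ be real analytic, with $\mathcal F(0,X_0(\nu),\nu)=0$. Suppose that no eigenvalue of $L=\partial_X\mathcal F(0,X_0(\nu_0),\nu_0)$ is a positive integer. Then, for $\nu$ near $\nu_0$, the problem
\[
t\dot X=\mathcal F(t,X,\nu),\qquad X(0)=X_0(\nu)
\]
has a unique solution analytic near $t=0$. It is jointly analytic in $(t,\nu)$.
\end{lemma}

\begin{proof}
The equation determines the Taylor coefficients. On series $\sum_{j\ge1}Y_jt^j$ with the norm $\sum|Y_j|r^j$, the operator $t\partial_t-L$ has an inverse bounded by $\sup_{j\ge1}|(j-L)^{-1}|$. For small $r$ and $|\nu-\nu_0|$, the equation for $Y=X-X_0(\nu)$ is therefore solved by a contraction which depends analytically on $\nu$.
\end{proof}

\begin{lemma}\label{left}
For $\lambda>0$, $\zeta<0$ and $\eps\ge0$, the system \eqref{system} has a solution near $t=0$ with $a$ odd, $b$ and $z$ even, and
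\[
\dot a(0)=1,\qquad b(0)=\lambda,\qquad z(0)=\zeta .
\]
It has the following properties.

\smallskip
{\rm (i)} The rescaled functions
\[
\tilde a(t)=\lambda^{-1}a(\lambda t),\qquad \tilde b(t)=\lambda^{-1}b(\lambda t),\qquad \tilde z(t)=\lambda^{-2}\big(z(\lambda t)-\zeta\big)
\]
are jointly analytic in $(t,\lambda,\zeta,\eps)$, also at $\lambda=0$.

\smallskip
{\rm (ii)} If $\eps=1/(4m+8)$, then \eqref{ansatz} is a smooth Einstein metric near $\{0\}\times\Sp^{4m+3}$ in $\R^{p+1}\times\Sp^{4m+3}$, and it is Einstein as long as the solution exists.

\smallskip
{\rm (iii)} The constraint \eqref{constraint} holds for $\eps=1/(4m+8)$ and for $\eps=0$.
\end{lemma}

\begin{proof}
Use the unknowns $A=\tilde a/t$, $A_1=\tilde a'$, $\tilde b$, $B_1=\tilde b'/t$, $\tilde z$ and $C_1=\tilde z'/t$. Up to terms of the form $t^2$ times an analytic function of $t^2$, the unknowns and the parameters, \eqref{system} reads
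\begin{gather*}
tA'=A_1-A,\qquad tA_1'=(p-1)\frac{1-A_1^2}{A},\qquad t\tilde b'=0,\qquad t\tilde z'=0,\\
tB_1'=-\Big(1+\frac{pA_1}{A}\Big)B_1+\frac2{\tilde b}+\lambda^2\tilde b\Big((1-8\eps)\frac qs-1\Big),\\
tC_1'=-\Big(1+\frac{pA_1}{A}\Big)C_1-2z+12q .
\end{gather*}
Here $z=\zeta+\lambda^2\tilde z$ and $q=\eps\lambda^2\tilde b^2/s$. At $t=0$ take $A=A_1=\tilde b=1$ and $\tilde z=0$, and choose $B_1,C_1$ so that the last two right-hand sides vanish. The linearization has eigenvalues $-1$, $-2(p-1)$, $0$, $0$, $-(p+1)$, $-(p+1)$. Lemma~\ref{BB} gives the solution and (i). The parity follows from uniqueness.

For $\eps=1/(4m+8)$, the parity makes $\hat g$ smooth at $t=0$. By \eqref{system}, $Rc(\hat g)-\hat g=e(t)\,dt^2$, and $e$ is bounded near $t=0$. The contracted Bianchi identity gives $\dot e+2He=0$. Hence $e\,(a^pb^3c^N)^2$ is constant, and so $e=0$. This proves (ii) and the first case of (iii). The second case follows by letting $m\to\infty$.
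\end{proof}

We denote the maximal extension of this solution by $\gamma(\lambda,\zeta,\eps)$.

\section{The local structure near the second singular orbit}\label{outer}

In this section we find two conditions, imposed at a fixed large value $z=z_0$, which force $\Sp^{4m+3}$ to collapse smoothly at $z=1/\eps$. It is essential that $z_0$ does not depend on $m$.

Consider a solution of \eqref{system} and \eqref{constraint} on an interval where $z$, $\dot z$, $s$ and $1-q$ are positive. We take $z$ as the independent variable and put
\[
D=z\frac{d}{dz},\qquad x=\eps z=1-s,\qquad \delta=\frac1z .
\]
Thus $\eps=x\delta$. Define $Z=(Z_1,Z_2)$, $V=(V_1,V_2)$ and $\Phi$ by
\begin{equation}\label{vars}
\begin{gathered}
U:=\frac z{a^2}=\alpha^{-2}e^{Z_1},\qquad W:=z\Big(\frac1{b^2}-\frac\eps s\Big)=\beta^{-2}e^{Z_2},\\
V=DZ,\qquad \dot z^2=4sz\Phi .
\end{gathered}
\end{equation}
For $\eps>0$ we have $W=z(b^{-2}-c^{-2})$. This combination will stay almost constant while $b/c$ increases from nearly $0$ to $1$. We use the maximum norm on $\R^2$.

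\begin{lemma}\label{normalform}
There are $\delta_0>0$ and functions $\Phi>0$, $\Phi_1$ and $G=(G_1,G_2)$ of $(x,\delta,Z,V)$, independent of $\eps$ and real analytic near
\[
\mathcal K=\{0\le x\le1,\ \ 0\le\delta\le\delta_0,\ \ |Z|\le1,\ \ |V|\le1\},
\]
with the following property. As long as a solution lies in $\mathcal K$, the quantity $\Phi$ in \eqref{vars} is given by the function $\Phi=1+s\delta\Phi_1$, and
\begin{equation}\label{outereq}
\frac{dZ}{dz}=\frac Vz,\qquad 2(1-\eps z)\frac{dV}{dz}-V=\frac1z\,G\Big(\eps z,\frac1z,Z,V\Big).
\end{equation}
Moreover, $G_1=G_2$ whenever $x=0$, $Z_1=Z_2$ and $V_1=V_2$.
\end{lemma}

\begin{proof}
Let $E=x+sW$, which is positive on $\mathcal K$. Then $q=x/E$ and $b^2/s=z/E$. Since $Dx=x$ and $Ds=-x$, we have
\[
J:=D\log\frac{b^2}s=1-\frac{DE}{E}=\frac WE(1-sV_2).
\]
Consequently
\[
\Big(\frac{\dot a}a,\ \frac{\dot b}b,\ \frac{\dot s}{2s}\Big)=\frac{\dot z}{2s}\big(s\delta(1-V_1),\ s\delta J-\eps,\ -\eps\big),\qquad \Big(\frac{\dot z}{2s}\Big)^2=\frac{\Phi}{s\delta}.
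\]
Multiplying \eqref{constraint} by $s\delta$ gives $\Phi\,\mathcal Q=\mathcal P$, where
\begin{align*}
\mathcal Q={}&\big[1-5\eps-s\delta\big(p(1-V_1)+3J\big)\big]^2\\
&-ps^2\delta^2(1-V_1)^2-3(s\delta J-\eps)^2-\eps(1-8\eps),\\
\mathcal P={}&(1-8\eps)(1-3\delta q)+6\delta^2E+s\delta\big(p(p-1)\delta U-p-2\big).
\end{align*}
Substitute $\eps=x\delta$ and regard $x,\delta,Z,V$ as independent variables. For $\delta=0$ we have $\mathcal P=\mathcal Q=1$. For $s=0$ we have $E=q=1$ and $\eps=\delta$, so that
\[
\mathcal P=\mathcal Q=1-11\delta+30\delta^2 .
\]
Hence, if $\delta_0$ is small, $\Phi=\mathcal P/\mathcal Q$ is positive and analytic near $\mathcal K$, and $\Phi=1+s\delta\Phi_1$ with $\Phi_1$ analytic.

By the equation for $\Delta z$, every function $\varphi$ of $z$ satisfies
\[
\tfrac12\Delta\varphi=2s\delta\Phi\,D^2\varphi-\kappa D\varphi,\qquad \kappa:=1+2\delta(\Phi-3q).
\]
For $\varphi=\log a^2$ we have $D\varphi=1-V_1$, and we obtain
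\begin{equation}\label{V1}
2s\delta\Phi\,DV_1-\kappa V_1=-\delta\big(2\Phi-6q+(p-1)U\big).
\end{equation}

Next take $\varphi=\log(b^2/s)$. By \eqref{ricci},
\[
\tfrac12\Delta\varphi=r_b-r_c=\Big(\frac1{b^2}-\frac1{c^2}\Big)\big(2-(N+6)q\big)=2\delta W-(1-2\eps)\frac WE .
\]
The first and last expressions agree also for $\eps=0$, by \eqref{system}. Furthermore,
\[
DJ=\frac WE\,(K-sDV_2),\qquad K:=(1-sV_2)(V_2-1+J)+xV_2 .
\]
After multiplication by $E/W$, the equation for $\varphi$ therefore becomes
\[
2s\delta\Phi\,(K-sDV_2)+s\kappa V_2=2\delta(\Phi-3q+E+x).
\]
The right-hand side is divisible by $s$. Indeed, $1-q=sW/E$ and $E-1=s(W-1)$, so
\[
\Phi-3q+E+x=s\Big(\delta\Phi_1+\frac{3W}E+W-2\Big).
\]
It follows that
\begin{equation}\label{V2}
2s\delta\Phi\,DV_2-\kappa V_2=2\delta\Big(\Phi K-\delta\Phi_1-\frac{3W}E-W+2\Big).
\end{equation}

Now $\delta D=d/dz$, and $\kappa/\Phi-1$ is divisible by $\delta$. Dividing \eqref{V1} and \eqref{V2} by $\Phi$ gives \eqref{outereq}.

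If $x=0$, then $q=K=0$ and $E=W$. The right-hand sides of \eqref{V1} and \eqref{V2} are then $-\delta\big(2\Phi+(\ell-1)e^{Z_i}\big)$ for $i=1,2$. This proves the last assertion.
\end{proof}

Let $C_0$ bound $|G|$ on $\mathcal K$, as well as its Lipschitz constants in $Z$ and in $V$. We fix
\[
z_0=\max\{\delta_0^{-1},\ 4C_0,\ 10(\ell+1)\}.
\]
For $0\le\eps\le1/(2z_0)$, put $I_\eps=[z_0,1/\eps)$, with $I_0=[z_0,\infty)$.

\begin{lemma}\label{graph}
For $0\le\eps\le1/(2z_0)$ and $|Z^0|<1/2$, the system \eqref{outereq} has exactly one solution on $I_\eps$ with $Z(z_0)=Z^0$ and $|Z|,|V|\le1$. It satisfies $|Z|\le3/4$ and $|V|\le1/4$. Put $\Psi_\eps(Z^0)=V(z_0)$.

\smallskip
{\rm (i)} $\Psi_\eps(Z^0)$ is jointly continuous in $(\eps,Z^0)$.

\smallskip
{\rm (ii)} For $\eps=0$, the solution is a $C^1$ function of $Z^0$ with values in the bounded continuous functions on $I_0$. If $Z^0_1=Z^0_2$, the two components of $\Psi_0(Z^0)$ are equal.

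\smallskip
{\rm (iii)} For $\eps>0$, the solution is an analytic function of $s$ near $s=0$.
\end{lemma}

\begin{proof}
Let $\mu(z)=(1-\eps z)^{1/(2\eps)}$ if $\eps>0$, and $\mu(z)=e^{-z/2}$ if $\eps=0$. This function decreases to $0$ on $I_\eps$, and $\mu'=-\mu/(2s)$. For $0<\theta\le1$ define $\sigma=\sigma(z,\theta)\ge z$ by $\mu(\sigma)=\theta\mu(z)$. Integrating $(\mu V)'$, we see that for bounded $V$ the problem is equivalent to
\begin{equation}\label{integral}
\begin{gathered}
Z(z)=Z^0+\int_{z_0}^z\frac{V(u)}u\,du,\\
V(z)=-\int_0^1\frac1\sigma\,G\Big(\eps\sigma,\frac1\sigma,Z(\sigma),V(\sigma)\Big)\,d\theta .
\end{gathered}
\end{equation}
Put $\|V\|=\sup z|V(z)|$. By \eqref{integral}, every solution with $|Z|,|V|\le1$ has $\|V\|\le C_0$. Conversely, let $V$ be continuous with $\|V\|\le C_0$, and define $Z$ by the first formula. Then $|V|\le1/4$ and $|Z-Z^0|\le1/4$. The right-hand side $\mathcal TV$ of the second formula satisfies
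\[
\|\mathcal TV\|\le C_0,\qquad \|\mathcal TV-\mathcal T\tilde V\|\le\frac{2C_0}{z_0}\|V-\tilde V\|\le\frac12\|V-\tilde V\| .
\]
This proves existence and uniqueness.

If $(\eps_i,Z^0_i)\to(\eps,Z^0)$, the corresponding solutions have uniformly bounded derivatives on compact subsets of $I_\eps$. By uniqueness, every subsequential limit is the solution for $(\eps,Z^0)$. This proves (i).

The map $\mathcal T$ is $C^1$ in $(Z^0,V)$, so its fixed point is $C^1$ in $Z^0$. If $\eps=0$ and $Z^0_1=Z^0_2$, then $\mathcal T$ preserves the condition $V_1=V_2$ by Lemma~\ref{normalform}. This proves (ii).

Let $\eps>0$. The map $\mathcal T$ preserves continuity on the closed interval $[z_0,1/\eps]$. Hence the solution is continuous at $s=0$, where $V+\eps G=0$ by \eqref{integral}. In the variable $s$, the system is
\[
s\frac{dZ}{ds}=-\frac{sV}{1-s},\qquad s\frac{dV}{ds}=-\frac1{2\eps}\Big(V+\frac{\eps}{1-s}\,G\Big).
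\]
The eigenvalues of its linearization at $s=0$ are $0$, $0$ and those of $-\frac1{2\eps}(I+\eps\,\partial_VG)$. The latter have negative real part. Lemma~\ref{BB} gives an analytic solution $(\tilde Z,\tilde V)$ with the same value at $s=0$. It also satisfies the second formula in \eqref{integral}. On a short interval $0\le s\le s_1$ we thus have
\[
\sup|V-\tilde V|\le\tfrac14\big(\sup|V-\tilde V|+\sup|Z-\tilde Z|\big)\le\tfrac14(1+2s_1)\sup|V-\tilde V| .
\]
So the two solutions coincide there, which proves (iii).
\end{proof}

\begin{theorem}\label{closing}
Let $\eps=1/(4m+8)\le1/(2z_0)$. Suppose that at some time $t_0$ the solution $\gamma(\lambda,\zeta,\eps)$ satisfies
\begin{equation}\label{match}
z=z_0,\qquad \dot z>0,\qquad |Z|<\tfrac12,\qquad V=\Psi_\eps(Z).
\end{equation}
Then it defines a smooth Einstein metric on the standard sphere $\Sp^{4m+4+p}$. At the points of the singular orbit $\Sp^p$, all sectional curvatures are at most $C\eps$, where $C$ depends only on $p$.
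\end{theorem}

\begin{proof}
By Lemma~\ref{normalform} and uniqueness for ordinary differential equations, after $t_0$ the solution follows the one given by Lemma~\ref{graph}. Along the latter, \eqref{vars} shows that $a,b,c,\dot z$ stay between positive constants, and $\dot a,\dot b,\dot c$ stay bounded, while $z$ ranges in a compact subset of $I_\eps$. So the solution continues, with $\dot z>0$, until $z\to1/\eps$, that is, until $c\to0$.

Regard $c$ as the radius $|X|$ of $X\in\R^{4m+4}$, so that $s=\eps|X|^2$. We have
\[
\frac1{\dot c^2}=\frac1{x\Phi}=1+sB,\qquad B:=\frac{1-x\delta\Phi_1}{x\Phi},\qquad b^2-c^2=-\eps c^4\frac WE .
\]
If $I_1,I_2,I_3$ are the complex structures which generate the Hopf action, then
\begin{equation}\label{tip}
\hat g=|dX|^2+\eps B\,\langle X,dX\rangle^2-\eps\frac WE\sum_{j=1}^3\langle I_jX,dX\rangle^2+\frac{x}{\eps U}\,g_{\Sp^p}.
\end{equation}
By Lemma~\ref{graph}(iii), the coefficients are analytic in $|X|^2$. Thus $\hat g$ extends smoothly over $\{X=0\}\times\Sp^p$. Together with Lemma~\ref{left}(ii), this gives an Einstein metric on the union of $D^{p+1}\times\Sp^{4m+3}$ and $\Sp^p\times D^{4m+4}$, glued by the identity. This union is the standard sphere.

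Finally, write $\eps\hat g$ in the coordinate $\sqrt\eps X$. By \eqref{tip}, its curvature at $X=0$ is determined by the values of $B$, $W$, $U$ and $V_1$ there, and these are bounded in terms of $p$. The two quadratic tensors in \eqref{tip} have second derivatives whose operator norms are bounded independently of $m$. Hence the sectional curvatures of $\eps\hat g$ at $X=0$ are at most $C$.
\end{proof}

\section{The structure of the limiting equations}\label{inner}

In this section $\eps=0$. Write
\[
a=\alpha\rho\,e^{3y},\qquad b=\beta\rho\,e^{-py},\qquad S(y)=\frac{pe^{-6y}+3e^{2py}}{\ell}.
\]
The function $S$ is proper and strictly convex, with $S(0)=1$, $S'(0)=0$ and $S''(0)=12p$. Put
\[
d\tau=\frac{dt}\rho,\qquad \psi=\dot\rho,\qquad v=\rho\dot y,\qquad \chi=\frac{\dot z}{2\rho}.
\]
Then \eqref{system} becomes
\begin{equation}\label{auto}
\begin{aligned}
\rho_\tau&=\psi\rho, &\qquad \psi_\tau&=(\ell-1)\big(S(y)-\psi^2\big)+\rho^2(\chi\psi-1),\\
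y_\tau&=v, & v_\tau&=-\big((\ell-1)\psi-\rho^2\chi\big)v-\frac{\ell-1}{6p}S'(y),\\
z_\tau&=2\rho^2\chi, & \chi_\tau&=-z-(\ell+1)\psi\chi+\rho^2\chi^2 .
\end{aligned}
\end{equation}
This system is regular at $\rho=0$. The sets $\{\rho=0\}$ and $\{y=v=0\}$ are invariant, and there is a line of equilibria
\[
P_\zeta:\qquad \rho=y=v=0,\qquad \psi=1,\qquad z=\zeta,\qquad \chi=-\frac\zeta{\ell+1}.
\]

\subsection{Convergence to solutions with a conical tip}
For $y\equiv0$, the equations for $(\rho,z)$ have the form considered in Lemma~\ref{left}, with $\ell$ in place of $p$ and with $b$ omitted. The same proof gives a solution $\gamma_\zeta$, analytic in $(t,\zeta)$, with $\rho$ odd, $z$ even, $\dot\rho(0)=1$ and $z(0)=\zeta$. For $\zeta_*=-(\ell+1)$ it is the Ricci-flat cone
\begin{equation}\label{cone}
\rho=t,\qquad z=t^2-(\ell+1).
\end{equation}

Along $\gamma(\lambda,\zeta,0)$ we have $y\to-\infty$ as $t\to0$. Hence $(y,v)$ never vanishes. Let $\vartheta$ be the continuous argument of $y-iv$ which lies in $(\pi/2,3\pi/2)$ for small $t$. It depends continuously on $(t,\lambda,\zeta)$, and
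\begin{equation}\label{angle}
\vartheta_\tau=\frac{v^2-yv_\tau}{y^2+v^2}.
\end{equation}
This derivative equals $1$ when $y=0$. Therefore $\vartheta$ never drops by more than $\pi$ below an earlier value.

The next lemma is a version of B\"ohm's convergence theorem \cite{B1}.

\begin{lemma}\label{convergence}
Let $\lambda_i\to0$ and $\zeta_i\to\zeta<0$. After translations of $\tau$, the solutions $\gamma(\lambda_i,\zeta_i,0)$ converge to $\gamma_\zeta$, uniformly on compact subsets of the $\tau$-interval of $\gamma_\zeta$. In particular, $\gamma_\zeta$ satisfies \eqref{constraint}.

Suppose also that $\gamma_\zeta$ reaches $z=z_0$, and that $\dot z>0$ at the first such time. Then the same holds for $\gamma(\lambda_i,\zeta_i,0)$ when $i$ is large. The first points of intersection with $\{z=z_0\}$ converge to that of $\gamma_\zeta$, and the values of $\vartheta$ there tend to $+\infty$.
\end{lemma}

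\begin{proof}
By Lemma~\ref{left}(i), at $t=\lambda_it_1$, with $t_1>0$ small and fixed, the solutions converge to a point of $\{\rho=0,\ z=\zeta\}$ with $y<0$ and $\psi>0$. We first follow the trajectory of \eqref{auto} through this point. It corresponds to B\"ohm's Ricci-flat metric \cite{B2}.

Multiplying \eqref{constraint} by $\rho^2$ and passing to the limit gives
\[
\psi^2=S(y)+\frac{3p}{\ell-1}v^2,\qquad\text{and hence}\qquad \psi_\tau=-3pv^2 .
\]
So $\psi\ge1$ is non-increasing, and $(y,v)$ is bounded. On the limit set of $(y,v,\psi)$ we have $v=0$, and thus $S'(y)=0$. Therefore $(y,v,\psi)\to(0,0,1)$. The equation for $\chi$ now shows that the trajectory tends to $P_\zeta$. The numerator in \eqref{angle} is
\[
v^2+(\ell-1)yv+2(\ell-1)y^2+o(y^2+v^2).
\]
The quadratic form is positive definite because $\ell-1<8$. This is where $p\le5$ is used. Hence $\vartheta\to+\infty$ along this trajectory.

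By continuous dependence and a diagonal argument, there are times $\tau_i$ at which the $i$-th solution tends to $P_\zeta$, and such that
\begin{equation}\label{diag}
\vartheta(\tau_i)\to+\infty,\qquad \sup_{\tau\le\tau_i}|z-\zeta|\to0 .
\end{equation}

We next follow the solutions away from $P_\zeta$. Put $\xi=\big(y,v,\psi-1,\chi+\frac z{\ell+1}\big)$. Near $P_\zeta$,
\[
\xi_\tau=L(z)\xi+O(|\xi|^2+\rho^2).
\]
The eigenvalues of $L(z)$ are $-2(\ell-1)$, $-(\ell+1)$ and the roots of $\nu^2+(\ell-1)\nu+2(\ell-1)$. All have negative real part. So, for a suitable Euclidean norm, in a neighborhood of $P_\zeta$ we have
\[
|\xi|_\tau\le C\rho^2,\qquad |z_\tau|\le C\rho^2,\qquad \tfrac12\rho\le\rho_\tau\le2\rho .
\]
As long as the $i$-th solution stays in this neighborhood after $\tau_i$, integration gives
\[
|\xi|+|z-\zeta|\le o(1)+2C\rho^2 .
\]
Thus it stays there until $\rho$ reaches a small fixed number $r$. The time this takes tends to infinity. Translate $\tau$ so that $\rho(0)=r$. Every subsequential limit is then a solution on $(-\infty,0]$ with
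\[
0<\rho\le re^{\tau/2},\qquad |\xi|+|z-\zeta|\le2C\rho^2 .
\]
Such a solution lies on the strong unstable manifold of $P_\zeta$. The only eigenvalue at $P_\zeta$ with positive real part is $1$, with eigenvector $\partial_\rho$. So this manifold contains exactly one orbit with $\rho>0$. As $\gamma_\zeta$ tends exponentially to $P_\zeta$ when $\tau\to-\infty$, that orbit is $\gamma_\zeta$.

The remaining assertions follow from continuous dependence, \eqref{diag} and the observation after \eqref{angle}.
\end{proof}

\subsection{Transversality at the cone}
Suppose that a solution, for any $\eps\in[0,1/(2z_0)]$, first reaches $z=z_0$ with $\dot z>0$ and $|Z|<1/2$. We define its {\it defect} at that point by
\[
\mathcal D=(\mathcal D_1,\mathcal D_2)=V-\Psi_\eps(Z).
\]
For the cone \eqref{cone} we have
\[
Z_1=Z_2=\log\frac z{z+\ell+1},\qquad V_1=V_2=\frac{\ell+1}{z+\ell+1}.
\]
These are at most $1/10$ in absolute value on $I_0$. By the uniqueness in Lemma~\ref{graph}, the cone has defect zero. The defect of $\gamma_\zeta$ is therefore defined for $\zeta$ near $\zeta_*$. By Lemma~\ref{graph}(ii), it has the form $(h(\zeta),h(\zeta))$, where $h$ is $C^1$ and $h(\zeta_*)=0$.

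\begin{lemma}\label{transversal}
We have $h'(\zeta_*)\neq0$.
\end{lemma}

\begin{proof}
Put $\phi=\dot z/2$. Along $\gamma_\zeta$, equations \eqref{system} and \eqref{constraint} give
\begin{equation}\label{rot}
\ddot\rho=(\ell-1)\frac{1-\dot\rho^2}\rho+\phi\dot\rho-\rho,\qquad \dot\phi=1+\ell\,\frac{\ddot\rho}\rho .
\end{equation}
Let $\rho_1,\phi_1$ be the derivatives of $\rho,\phi$ with respect to $\zeta$ at $\zeta_*$, and put $\eta=\dot\rho_1$. Then
\[
\dot\eta=-\frac{2(\ell-1)}t\eta+t\eta+\phi_1-\rho_1,\qquad \dot\phi_1=\frac\ell t\dot\eta .
\]
Differentiating the first equation and using the second, we obtain
\begin{equation}\label{eta}
\frac d{dt}\Big(t^{\ell-2}e^{-t^2/2}\,\dot\eta\Big)=2(\ell-1)\,t^{\ell-4}e^{-t^2/2}\,\eta .
\end{equation}
The equation $\Delta z=-2z$ gives $\dot\phi(0)=-\zeta/(\ell+1)$. By \eqref{rot},
\[
\eta=-\frac{t^2}{2\ell(\ell+1)}+O(t^4).
\]
It follows from \eqref{eta} that $\eta$ stays negative, and that $t^{\ell-2}e^{-t^2/2}\dot\eta$ is negative and decreasing. Hence $\eta\to-\infty$ as $t\to\infty$.

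Suppose that $h'(\zeta_*)=0$. Compare $\gamma_\zeta$, written in the variables $(Z,V)$, with the solution of Lemma~\ref{graph} having the same value of $Z(z_0)$. Both families solve \eqref{outereq}, and their data at $z_0$ agree to first order at $\zeta_*$. So their $\zeta$-derivatives at $\zeta_*$ agree on $I_0$. By Lemma~\ref{graph}(ii), these derivatives are bounded.

On $\gamma_\zeta$ we have $\rho^2=ze^{-Z_1}$, and so
\[
\dot\rho=e^{-Z_1/2}(1-V_1)\sqrt{\Phi(0,1/z,Z,V)} .
\]
Thus the $\zeta$-derivative of $\dot\rho$ at fixed $z$ is bounded on $I_0$. Since $\ddot\rho=0$ on the cone, it equals the derivative at fixed $t$, which is $\eta$. This is a contradiction.
\end{proof}

\section{The proofs of the main theorems}\label{proofs}

We first solve the matching condition.

\begin{theorem}\label{solutions}
Let $k\ge1$. For all sufficiently large $m$ there are $k$ distinct pairs $(\lambda,\zeta)$, with $0<\lambda\le1$ and $\zeta<0$, for which $\gamma\big(\lambda,\zeta,\frac1{4m+8}\big)$ satisfies \eqref{match}.
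\end{theorem}

\begin{proof}
By Lemma~\ref{transversal} we can choose $\zeta_-<\zeta_*<\zeta_+<0$ so that $h$ is defined on $[\zeta_-,\zeta_+]$ and $h(\zeta_-)h(\zeta_+)<0$. By Lemma~\ref{convergence} and compactness of this interval, there is $\lambda_0\in(0,1]$ with the following properties.

\smallskip
(a) The defect of $\gamma(\lambda,\zeta,0)$ is defined and continuous on $(0,\lambda_0]\times[\zeta_-,\zeta_+]$.

\smallskip
(b) For $\zeta=\zeta_\pm$ and $0<\lambda\le\lambda_0$, the component $\mathcal D_1$ has the sign of $h(\zeta_\pm)$.

\smallskip
(c) The angle $\vartheta$ at $z=z_0$ tends to $+\infty$ as $\lambda\to0$, uniformly in $\zeta$.

\smallskip
Consider the complex number
\[
\Gamma=(Z_2-Z_1)-i(\mathcal D_2-\mathcal D_1),
\]
evaluated at $z=z_0$. For $\eps=0$ we have $Z_2-Z_1=2\ell y$. If $y=0$, then Lemma~\ref{graph}(ii) gives
\[
\mathcal D_2-\mathcal D_1=V_2-V_1=\frac{2\ell z_0}{\rho\dot z}\,v .
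\]
Since $(y,v)\ne0$, it follows that $\Gamma/(y-iv)$ never lies in $(-\infty,0]$. Thus $\Gamma\neq0$, and $\Gamma$ has a continuous argument $\Theta$ with $|\Theta-\vartheta|<\pi$. By (c), we can choose an integer $j_0$, and then $\lambda_1\in(0,\lambda_0)$, so that
\begin{equation}\label{sides}
\Theta(\lambda_0,\zeta)<j_0\pi,\qquad \Theta(\lambda_1,\zeta)>(j_0+k)\pi\qquad\text{for all }\zeta\in[\zeta_-,\zeta_+].
\end{equation}

Now restrict $(\lambda,\zeta)$ to the compact rectangle $[\lambda_1,\lambda_0]\times[\zeta_-,\zeta_+]$. By Lemma~\ref{left}(i), continuous dependence and Lemma~\ref{graph}(i), the functions $\mathcal D$ and $\Gamma$ remain defined and continuous on it for small $\eps>0$. They converge uniformly as $\eps\to0$. So, for $\eps=1/(4m+8)$ with $m$ large, $\Gamma$ has no zeros and has a continuous argument $\Theta$ satisfying \eqref{sides}. The signs in (b) also persist.

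For each $j=j_0+1,\dots,j_0+k$, the Poincar\'e--Miranda theorem gives a point of the rectangle where
\[
\mathcal D_1=0,\qquad \Theta=j\pi .
\]
There $\Gamma$ is real, so $\mathcal D_2=\mathcal D_1=0$. This is \eqref{match}. The $k$ points are distinct because $\Theta$ takes different values at them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmeinstein}]
Every large $n$ can be written as $n=4m+3+p$ with $p\in\{2,3,4,5\}$ and $m$ large. Theorems~\ref{solutions} and~\ref{closing} give $k$ Einstein metrics on $\Sp^{n+1}$ with the stated symmetry.

The orbit $\{t=0\}$ is totally geodesic, and so are its Hopf fibers, which are round spheres of radius $\lambda$. Hence some sectional curvature at $t=0$ equals $\lambda^{-2}\ge1$. At the other singular orbit, all sectional curvatures are at most $C\eps<1$ for large $m$. Thus the metrics are inhomogeneous.

It remains to distinguish them. An orbit of the identity component of the isometry group is a connected union of level sets of $t$. If it contained more than one level set, it would be open and closed, and the metric would be homogeneous. So these orbits are exactly the level sets of $t$. An isometry between two of our metrics therefore preserves $\{t=0\}$, the only orbit of dimension $4m+3$.

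This orbit has the metric $\lambda^2g_{\mathcal V}+(\eps^{-1}-\zeta)g_{\mathcal H}$. By \eqref{ricci}, its Ricci eigenvalues satisfy $r_b>2$ and $r_c<1$. So its isometry type determines the Hopf fibers, and hence $\lambda$. Its volume then determines $\zeta$. Therefore the $k$ metrics are pairwise non-isometric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmstatic}]
We pass to an equator, as in \cite{GHP}. Let $\hat g$ be one of the metrics above, and let $\omega_0,\dots,\omega_p$ be the linear coordinates on $\Sp^p$. The functions $a\omega_i$ are smooth on $\Sp^{n+1}$, because $a/t$ is smooth and even near $t=0$. The hypersurface $M=\{a\omega_0=0\}$ is the fixed set of an isometric reflection. It is a standard $\Sp^n$, with the induced metric
\[
g=dt^2+a^2g_{\Sp^{p-1}}+b^2g_{\mathcal V}+c^2g_{\mathcal H}.
\]
Let $f$ be the restriction of $a\omega_1$ to $M$. Under the identification of $M$ with the join of $\Sp^{p-1}$ and $\Sp^{4m+3}$, the set $\{f\ge0\}$ is a closed hemisphere bounded by $\{f=0\}$. This gives (ii).

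Let $\theta$ be the polar angle in the $(\omega_0,\omega_1)$-plane. Then $\hat g=g+f^2d\theta^2$ on $\{f>0\}\times\Sp^1$. The equation $Rc(\hat g)=\hat g$ therefore gives
\[
\mathrm{Hess}\,f=f\,(Rc-g),\qquad \Delta_g f=-f
\]
on $\{f>0\}$. By the reflection $\omega_1\mapsto-\omega_1$ and continuity, these hold on all of $M$. Taking the trace gives $R=n-1$, so \eqref{static} holds.

The totally geodesic hypersurface $M$ contains the orbit $\{t=0\}$ and meets the other singular orbit. Since $p\ge2$, the level sets of $t$ in $M$ are the orbits of the connected group $SO(p)\times Sp(m+1)$, and $\{t=0\}$ is again the only one of dimension $4m+3$. The preceding proof thus shows that the $k$ metrics $g$ are inhomogeneous and pairwise non-isometric.

Finally, if $g$ were Einstein, then $\mathrm{Hess}\,f=-\frac1nfg$. By Obata's theorem \cite{Ob}, $g$ would be round, and hence homogeneous. This proves (i).
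\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} S. Angenent and D. Knopf, {\em Ricci solitons, conical singularities, and nonuniqueness}, Geom. Funct. Anal., 32 (2022), 411--489.

\bibitem{Be} A.L. Besse, {\em Einstein manifolds}, Springer-Verlag, 1987.

\bibitem{B1} C. B\"ohm, {\em Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces}, Invent. Math., 134 (1998), 145--176.

\bibitem{B2} C. B\"ohm, {\em Non-compact cohomogeneity one Einstein manifolds}, Bull. Soc. Math. France, 127 (1999), 135--177.

\bibitem{BGH} W. Boucher, G.W. Gibbons and G.T. Horowitz, {\em Uniqueness theorem for anti-de Sitter spacetime}, Phys. Rev. D, 30 (1984), 2447--2451.

\bibitem{Bo} J.P. Bourguignon, {\em Une stratification de l'espace des structures riemanniennes}, Compositio Math., 30 (1975), 1--41.

\bibitem{BK} J.P. Bourguignon and H. Karcher, {\em Curvature operators: pinching estimates and geometric examples}, Ann. Sci. \'Ecole Norm. Sup., 11 (1978), 71--92.

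\bibitem{BGK} C.P. Boyer, K. Galicki and J. Koll\'ar, {\em Einstein metrics on spheres}, Ann. of Math., 162 (2005), 557--580.

\bibitem{BH} T. Buttsworth and L. Hodgkinson, {\em Computationally-assisted proof of a novel $O(3)\times O(10)$-invariant Einstein metric on $S^{12}$}, preprint, 2024.

\bibitem{Chi} H. Chi, {\em Positive Einstein metrics with $\mathbb S^{4m+3}$ as the principal orbit}, Compos. Math., 160 (2024).

\bibitem{FM} A. Fischer and J. Marsden, {\em Deformations of the scalar curvature}, Duke Math. J., 42 (1975), 519--547.

\bibitem{GHP} G.W. Gibbons, S.A. Hartnoll and C.N. Pope, {\em Bohm and Einstein--Sasaki metrics, black holes, and cosmological event horizons}, Phys. Rev. D, 67 (2003), 084024.

\bibitem{Je} G.R. Jensen, {\em Einstein metrics on principal fibre bundles}, J. Differential Geom., 8 (1973), 599--614.

\bibitem{Kim} J. Kim, {\em Vacuum static spaces with harmonic curvature}, arXiv:2308.15924.

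\bibitem{KS} J. Kim and J. Shin, {\em Four-dimensional static and related critical spaces with harmonic curvature}, Pacific J. Math., 295 (2018), 429--462.

\bibitem{Ko} O. Kobayashi, {\em A differential equation arising from scalar curvature function}, J. Math. Soc. Japan, 34 (1982), 665--675.

\bibitem{La} J. Lafontaine, {\em Sur la g\'eom\'etrie d'une g\'en\'eralisation de l'\'equation diff\'erentielle d'Obata}, J. Math. Pures Appl., 62 (1983), 63--72.

\bibitem{Li} F. Li, {\em Vacuum static spaces with harmonic curvature}, arXiv:2102.01280.

\bibitem{Me} V. Medvedev, {\em Spectral and nodal properties of static manifolds with boundary}, arXiv:2610.16974.

\bibitem{NW} J. Nienhaus and M. Wink, {\em Einstein metrics on the ten-sphere}, preprint, 2023.

\bibitem{Ob} M. Obata, {\em Certain conditions for a Riemannian manifold to be isometric with a sphere}, J. Math. Soc. Japan, 14 (1962), 333--340.

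\bibitem{Pe} G. Perelman, {\em The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{QY} J. Qing and W. Yuan, {\em A note on static spaces and related problems}, J. Geom. Phys., 74 (2013), 18--27.

\bibitem{YH} G. Yun and S. Hwang, {\em Rigidity of positively curved vacuum static spaces}, arXiv:2610.11726.

\end{thebibliography}
\end{document}
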